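\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}

\title[Incomplete character sums with arbitrary moduli]{Mixed incomplete character sums with arbitrary moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ and $g$ be rational functions, with $g$ not a polynomial. Cochrane, Granville and Zheng saved a power of $q$ in $\sum_{n\in I}\chi(f(n))e(g(n)/q)$, for intervals $I$ of length $q^\delta$, when $q$ is sufficiently smooth. We save a power for every modulus $q$, primes included, with $g$ replaced by $ag$ for almost all $a$ in any interval of length $q^\delta$. For $g(x)=1/x$ and $q$ prime this was known when $\delta>1/3$. There is still cancellation when $a$ runs over only $\exp((\log q)^{1/2+\epsilon})$ consecutive values and $I$ is just longer than every power of $\log q$; the latter range is best possible for sums with arbitrary weights. We deduce a power saving, with no average over $a$, for the analogous sums over fractions $m/n$ when the relevant zeros and poles are rational.
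\end{abstract}

\maketitle

\section{Introduction}
Let $\chi$ be a character mod $q$ and let $f(x),g(x)\in\mathbb Q(x)$. When $q$ is prime, Weil's bounds give cancellation in
\begin{equation}\label{eq:sum}
\sum_{n\in I}\chi(f(n))\,e\bigg(\frac{g(n)}q\bigg)
\end{equation}
for non-degenerate $f$ and $g$, once the interval $I$ has length $N>q^{1/2+\epsilon}$. Much shorter sums can be treated by Heath-Brown's $q$-analogue of van der Corput's method \cite{HB}, as Graham and Ringrose \cite{GR} showed. Cochrane, Granville and Zheng \cite{CGZ} recently used it to save a power of $q$ in \eqref{eq:sum} for $N\geq q^\delta$. They require the prime power divisors of $q$ to be at most $N^{1-\epsilon}$, apart from one prime which may be as large as $N^{2-2\epsilon}$. The proportion of such moduli tends to $0$ with $\delta$, the exponent saved is exponentially small in $1/\delta$, and the method stops at $\delta\asymp1/\log\log q$.

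One would like a result for every $q$. The zero-free half-plane announced in \cite{OA} provides one for the sums $\sum_{n\leq N}\chi(n)$, but it does not reach general rational functions or short intervals in arbitrary position.

\subsection{New results on incomplete character sums}
We remove all hypotheses on $q$, at the price of a short average over the numerator.

\begin{theorem}\label{thm:main}
Fix $0<\delta\leq1$ and $f(x),g(x)\in\mathbb Q(x)$, where $g(x)$ is not a polynomial, and let $\eta=\delta^2/(288(\deg g)^2)$. Suppose that
\begin{enumerate}[{\rm (a)}]
\item $\chi$ is any character to any modulus $q$;
\item $I$ and $J$ are any intervals, of lengths $N\geq q^\delta$ and $A\in[q^\delta,q]$.
\end{enumerate}
Then
\[
\bigg|\sum_{n\in I}\chi(f(n))\,e\bigg(\frac{ag(n)}q\bigg)\bigg|\leq N/q^{\eta}
\]
for all but $O(A/q^\eta)$ integers $a\in J$. The implicit constant depends only on $g$ and $\delta$.
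\end{theorem}

The theorem says nothing about a prescribed value such as $a=1$, so it does not contain the main result of \cite{CGZ}. A power saving for each individual $a$, when $q$ is prime and $\delta$ is small, remains open.

Averages of this kind with $g(x)=1/x$ go back to Friedlander and Iwaniec \cite{FI}. For a prime modulus $p$ and intervals in arbitrary position, Shparlinski \cite[Section 2.2]{Sh} used an argument of Cilleruelo and Garaev \cite{CG} to prove that
\begin{equation}\label{eq:Shp}
\sum_{a\in J}\sum_{n\in I}e\bigg(\frac{ca\overline n}p\bigg)\ll\big(A+(pN)^{1/2}\big)p^{o(1)}\qquad(p\nmid c).
\end{equation}
This is non-trivial only when $A^2N>p$, so that $\delta>1/3$ if $A=N=p^\delta$. We know of no published bound for all moduli and arbitrarily small $\delta$, even when $g(x)=1/x$.

Theorem \ref{thm:main} comes from a large sieve inequality which is uniform in the coefficients of $g$. Given $u(x),v(x)\in\mathbb Z[x]$, we call $g=u/v$ \emph{non-polynomial mod $q$} if there is no congruence
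\begin{equation}\label{eq:nonpoly}
ku(x)\equiv v(x)w(x)\pmod q
\end{equation}
with $1\leq k\leq\sqrt q$ and $w(x)\in\mathbb Z[x]$ of degree $<\sqrt{\log q}$. This holds if $g$ reduces to a non-polynomial rational function modulo every prime dividing $q$. It also holds for any fixed $g\in\mathbb Q(x)\setminus\mathbb Q[x]$ and all large $q$ (see Lemma \ref{lem:criteria}). For $1\leq A\leq q$ and $D\geq1$ we let
\begin{equation}\label{eq:H0}
H_0:=\exp\bigg(\frac{(\log A)^2}{72D^2\log q}\bigg).
\end{equation}

\begin{theorem}\label{thm:sieve}
Fix $D\geq1$ and $0<\epsilon\leq1$. Suppose that $g=u/v$ is non-polynomial mod $q$, with $\deg u,\deg v\leq D$. Let $I$ and $J$ be intervals of lengths $N$ and $A\leq q$, and suppose that $H:=\min\{N,H_0\}\geq2$. Then for any complex numbers $\beta_n$ we have
\begin{equation}\label{eq:sieve}
\frac1A\sum_{a\in J}\bigg|\sum_{n\in I}\beta_n\,e\bigg(\frac{ag(n)}q\bigg)\bigg|^2\ll\Delta N\sum_{n\in I}|\beta_n|^2,
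\end{equation}
where one may take
\begin{enumerate}[{\rm (i)}]
\item $\Delta=\log\log q/\log H$ in all cases;
\item $\Delta=H^{-\epsilon/30}$ if $H\geq\exp((\log q)^\epsilon)$;
\item $\Delta=q^\epsilon/H$ if $A\geq q^\epsilon$.
\end{enumerate}
The implicit constant depends only on $D$ and $\epsilon$.
\end{theorem}

The trivial bound corresponds to $\Delta=1$. By (i) there is cancellation as soon as
\[
\frac{\log N}{\log\log q}\to\infty\qquad\text{and}\qquad\frac{\log A}{\sqrt{\log q\,\log\log q}}\to\infty,
\]
which is far below the length $q^{c/\log\log q}$ needed for differencing.

The condition on $N$ cannot be weakened. Fix $C\geq1$, let $q$ be a large prime, and put $N=\lfloor(\log q)^C\rfloor$ and $z=(\log q)^{1/2}$. There are $\gg_CN$ integers $n\leq N$ that are $z$-smooth, and their least common multiple $R$ is at most $N^z=q^{o(1)}$. Let $\beta_n$ be their indicator function, $g(x)=R/x$ and $J=[1,\sqrt q]$. Then $e(ag(n)/q)=1+o(1)$ whenever $\beta_n\neq0$, so the left side of \eqref{eq:sieve} is $\gg_CN\sum|\beta_n|^2$. Polynomials must be excluded too, as one sees from $g(x)=x$ with $I=[1,N]$, $J=[1,A]$ and $AN=o(q)$.

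\subsection{Sums over fractions, and other consequences}
If the variable runs through fractions rather than integers, the sum supplies its own average. Suppose that all zeros and poles of $f$, and all poles of $g$, are rational. Let $L_0,\dots,L_k$ be pairwise non-proportional primitive integral linear forms in $m,n$ which vanish at these points $m/n$ and at infinity. We write $\sum^*$ for a sum over the pairs $(m,n)$ at which every $L_i$ is coprime to $q$.

\begin{theorem}\label{thm:fractions}
Fix $0<\delta\leq1$ and such $f$ and $g$, with $f\neq0$ and $g$ non-constant. There exist $\eta=\eta(f,g,\delta)>0$ and an integer $\mathcal M=\mathcal M(f,g)\geq1$ with the following property. If $(q,c\mathcal M)=1$, $\chi$ is a character mod $q$, and $I$ and $J$ are intervals of length at least $q^\delta$, then
\[
\sideset{}{^*}\sum_{m\in J,\ n\in I}\chi(f(m/n))\,e\bigg(\frac{cg(m/n)}q\bigg)\ll_{f,g,\delta}|I||J|/q^\eta.
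\]
\end{theorem}

Hooley \cite{Ho} conjectured square-root cancellation in incomplete Kloosterman sums. For very short sums we obtain this for almost all numerators in a short interval.

\begin{corollary}\label{cor:sqrt}
Fix $D\geq1$ and $0<\epsilon\leq\delta\leq1$, and let $g$, $I$ and $J$ be as in Theorem \ref{thm:sieve}, with $A\geq q^\delta$ and $N\leq q^{\delta^2/(72D^2)}$. Then for any $f$ and $\chi$ we have
\[
\bigg|\sum_{n\in I}\chi(f(n))\,e\bigg(\frac{ag(n)}q\bigg)\bigg|\leq N^{1/2}q^\epsilon
\]
for all but $O_{D,\epsilon}(A/q^\epsilon)$ integers $a\in J$.
\end{corollary}

The next result replaces the threshold $1/3$ in \eqref{eq:Shp} by $0$, for all moduli and with arbitrary coefficients.

\begin{corollary}\label{cor:bilinear}
Fix $0<\delta\leq1$. If $(c,q)=1$, $|\alpha_a|,|\beta_n|\leq1$, and $I$ and $J$ are intervals of lengths $N\geq q^\delta$ and $A\in[q^\delta,q]$, then
\[
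\sum_{a\in J}\sum_{\substack{n\in I\\(n,q)=1}}\alpha_a\beta_n\,e\bigg(\frac{ca\overline n}q\bigg)\ll_\delta AN/q^{\delta^2/200}.
\]
\end{corollary}

Finally we treat purely multiplicative sums to square moduli. Here $r$ may be prime.

\begin{corollary}\label{cor:square}
Fix $0<\delta\leq1$ and a non-constant $f(x)\in\mathbb Q(x)$, and let $\eta=\delta^2/(800(\deg f)^2)$. If $\chi$ is a primitive character mod $r^2$, and $I$ and $J$ are intervals of lengths $N\geq r^\delta$ and $A\in[r^\delta,r]$, then
\[
\sum_{a\in J}\bigg|\sum_{n\in I}\chi(f(n+ar))\bigg|\ll_{f,\delta}AN/r^{\eta}.
\]
\end{corollary}

\subsection{The method}
By the large sieve, it suffices to show that the curve $y\equiv g(x)\pmod q$ has few points in any box of width $H$ and height $q/A$. Such a box may have height $q^{1-\delta}$, and then the congruence itself cannot be lifted to an equation. Instead we show that the points lie on the graph of another rational function, defined over $\mathbb Q$ and of degree about $\log q/\log A$. This function must have a pole, and so it takes few integer values.

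The first step is a determinant argument in the tradition of Bombieri and Pila \cite{BP} and Coppersmith \cite{Co}. Boneh, Halevi and Howgrave-Graham \cite{BHH} applied lattice methods of this kind to the leading digits of modular inverses. Passing from a congruence to a divisor problem is the strategy of Cilleruelo and Garaev \cite{CG}, who showed that a modular hyperbola mod $p$ has $p^{o(1)}$ points in any square of side less than $p^{1/4}$. Bourgain and Garaev \cite{BG} used resultants for a similar purpose.

\subsection*{Notation}
We write $e(t)=e^{2\pi it}$, and $\|t\|$ for the distance from $t$ to the nearest integer. The length of an interval is the number of integers it contains. For $f\in\mathbb Q(x)$ we write $f=f_+/f_-$ with $f_\pm\in\mathbb Z[x]$ coprime, and put $\deg f=\max\{\deg f_+,\deg f_-\}$ and $\chi(f(n))=\chi(f_+(n))\overline{\chi(f_-(n))}$. If $g=u/v$ then $g(n)$ means $u(n)\overline{v(n)}\pmod q$, and integers $n$ with $(v(n),q)>1$ are omitted from all sums and counts. The $p$-adic valuation $\nu_p$ is extended to an algebraic closure of $\mathbb Q_p$, and $\tau$ is the divisor function.

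\section{Counting divisors among polynomial values}

In this section we show that few values of a polynomial can divide a given integer. It is important that the bounds do not depend on the coefficients of the polynomial.

\begin{prop}\label{prop:divisors}
Let $F(x)\in\mathbb Z[x]$ be primitive of degree $n\geq1$, let $R$ be a positive integer, and let $\Lambda\geq\max\{3,n,\log R\}$. For $H\geq2$ let $T$ be the number of integers $h\in[1,H]$ for which $F(h)$ divides $R$. Then
\begin{enumerate}[{\rm (i)}]
\item $T\ll H\log\Lambda/\log H$;
\item $T\ll_\epsilon H^{1-\epsilon/10}$ if $0<\epsilon\leq1$ and $H\geq\exp(\Lambda^\epsilon)$;
\item $T\leq2n\tau(R)$.
\end{enumerate}
\end{prop}

We first replace the $p$-adic roots of $F$ by integers. The device of setting aside the term of largest valuation is due to Erd\H os; see for example \cite{ES}.

\begin{lemma}\label{lem:roots}
For each prime $p$ there are integers $c_{p,1},\dots,c_{p,n}\in[1,H]$ such that
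\[
\nu_p(F(h))\leq\sum_{i=1}^n\nu_p(h-c_{p,i})
\]
for every integer $h\in[1,H]$ different from all of them.
\end{lemma}

\begin{proof}
Factor $F(x)=\kappa\prod_{i=1}^n(b_ix-a_i)$ over an algebraic closure of $\mathbb Q_p$, with $\min\{\nu_p(a_i),\nu_p(b_i)\}=0$ for each $i$. Since $F$ is primitive, Gauss's lemma gives $\nu_p(\kappa)=0$. Let $c=c_{p,i}$ be an integer in $[1,H]$ that maximizes $\nu_p(b_ic-a_i)$. It suffices to show that $\nu_p(b_ih-a_i)\leq\nu_p(h-c)$. If $\nu_p(b_i)>0$ then the left side is $0$. If $\nu_p(b_i)=0$ then the inequality follows from $b_i(h-c)=(b_ih-a_i)-(b_ic-a_i)$ and the choice of $c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:divisors}]
Part (iii) holds because $F$ takes each value at most $n$ times. For (i) and (ii) we may assume that $H\geq\Lambda^{10}$. Indeed, otherwise (i) is trivial and the hypothesis of (ii) forces $H\ll_\epsilon1$.

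The integer $R$ has at most $2\Lambda$ distinct prime factors. Among the $h$ counted by $T$, discard those equal to some $c_{p,i}$ with $p\mid R$, and those within $H^{1/2}$ of a complex root of $F$. This removes $O(\Lambda^2+\Lambda H^{1/2})=O(H^{3/5})$ integers. Let $\mathcal T$ be the set that remains. If $h\in\mathcal T$ then $|F(h)|\geq H^{n/2}$ and $F(h)\mid R$, so Lemma \ref{lem:roots} gives
\begin{equation}\label{eq:mass}
\frac12\log H\leq\sum_{p\mid R}\frac1n\sum_{i=1}^n\nu_p(h-c_{p,i})\log p.
\end{equation}

For any integer $c\in[1,H]$, the sum of $\nu_p(h-c)$ over the other integers $h\in[1,H]$ is at most $2H/(p-1)$. Summing \eqref{eq:mass} over $\mathcal T$ therefore yields
\[
|\mathcal T|\log H\leq4H\sum_{p\mid R}\frac{\log p}{p-1}\ll H\bigg(\sum_{p\leq\Lambda}\frac{\log p}p+\frac{\log R}\Lambda\bigg)\ll H\log\Lambda,
\]
which proves (i).

For (ii), choose $c_p$ uniformly at random from the list $c_{p,1},\dots,c_{p,n}$ for each $p\mid R$, and put
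\[
d(h):=\prod_{p\mid R}p^{\nu_p(h-c_p)}\qquad(h\in\mathcal T).
\]
By \eqref{eq:mass} the expectation of $\log d(h)$ is at least $\frac12\log H$, while $\log d(h)\leq2\Lambda\log H$ always. Hence $d(h)\geq H^{1/4}$ with probability at least $1/(8\Lambda)$. We can therefore fix the $c_p$ so that $d(h)\geq H^{1/4}$ for at least $|\mathcal T|/(8\Lambda)$ elements $h$ of $\mathcal T$.

For each of these $h$ let $d$ be the least divisor of $d(h)$ that is $\geq H^{1/4}$. Then $d=pd'$ with $p\mid R$ and $d'<H^{1/4}$, so there are at most $2\Lambda H^{1/4}$ possible values of $d$. Given $d$, the integer $h$ lies in one residue class mod $d$, by the Chinese Remainder Theorem. Rankin's trick, with $\sigma=\epsilon/2$, now gives
\[
\frac{|\mathcal T|}{8\Lambda}\leq\sum_d\bigg(\frac Hd+1\bigg)\leq H^{1-\sigma/4}\prod_{p\mid R}(1-p^{\sigma-1})^{-1}+2\Lambda H^{1/4}.
\]
The logarithm of the product is $\ll\sum_{k\leq2\Lambda}k^{\sigma-1}\ll_\epsilon\Lambda^\sigma\leq\sqrt{\log H}$, and $\Lambda\leq(\log H)^{1/\epsilon}$. Thus $|\mathcal T|\leq H^{1-\epsilon/8+o(1)}$ as $H\to\infty$, and (ii) follows.
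\end{proof}

\section{Counting solutions to congruences in a thin box}

The following estimate is the heart of the paper.

\begin{prop}\label{prop:box}
Fix $D\geq1$ and $0<\epsilon\leq1$. Suppose that $g=u/v$ is non-polynomial mod $q$, with $\deg u,\deg v\leq D$, and that $1\leq A\leq q$ and $2\leq H\leq H_0$. Then for any integers $M$ and $b$,
\[
\#\{n\in(M,M+H]:\ g(n)\equiv b+y\pmod q\text{ for some }|y|\leq q/A\}\ll\Delta H,
\]
where $\Delta$ is as in {\rm (i)}, {\rm (ii)} or {\rm (iii)} of Theorem \ref{thm:sieve}. The implicit constant depends only on $D$ and $\epsilon$.
\end{prop}

\subsection{Rational functions that are non-polynomial mod $q$}
If $g(x)$ is non-polynomial mod $q$, then so is $cg(x+M)+b$ for any integers $M$, $b$ and $c$ with $(c,q)=1$. This is because these operations take a congruence of the form \eqref{eq:nonpoly} to another one, and are invertible mod $q$.

\begin{lemma}\label{lem:criteria}
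The function $u/v$ is non-polynomial mod $q\geq2$ in each of the following cases:
\begin{enumerate}[{\rm (a)}]
\item for every prime $p\mid q$, we have $v\not\equiv0\pmod p$ and $v\nmid u$ in $\mathbb F_p[x]$;
\item $u/v\notin\mathbb Q[x]$ and $q$ is sufficiently large in terms of $u$ and $v$;
\item $v$ is monic, $u\neq0$, $\deg u<\deg v$, and the coefficients of $u$ are less than $\sqrt q$ in absolute value.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that \eqref{eq:nonpoly} holds.

(a) Since $k<q$, there is a prime $p$ with $t:=\nu_p(k)<\nu_p(q)$. Then $p^t$ divides $vw$, and so divides $w$ by Gauss's lemma. Dividing by $p^t$ we obtain $(k/p^t)u\equiv v\cdot(w/p^t)\pmod p$, a contradiction.

(b) Let $\ell$ be the leading coefficient of $v$, and let $D=\max\{\deg u,\deg v\}$. Write $\ell^Du=vw_0+r$ with $w_0,r\in\mathbb Z[x]$, $r\neq0$ and $\deg r<\deg v$. Then $kr\equiv vw_1\pmod q$, where $w_1=\ell^Dw-kw_0$ has degree less than $s:=D+\lceil\sqrt{\log q}\,\rceil$. Comparing the coefficients of $x^{\deg v+i}$ for $i=s-1,s-2,\dots,0$ in turn shows that $\ell^sw_1\equiv0\pmod q$. Hence $\ell^skr\equiv0\pmod q$. This is impossible for large $q$, since $\ell^skr$ is non-zero and its coefficients have size at most $q^{1/2+o(1)}$.

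(c) Comparing leading terms mod $q$ gives $w\equiv0$, and so $ku\equiv0\pmod q$. But $ku$ is non-zero, with coefficients less than $q$ in absolute value.
\end{proof}

\subsection{From a congruence to an equation}
Replacing $g(x)$ by $g(x+M)-b$, we may assume that $M=b=0$ in Proposition \ref{prop:box}. Let $\mathcal S\subset[1,H]$ be the set to be counted. For each $h\in\mathcal S$ we have $(v(h),q)=1$, and we select an integer $y_h$ with
\begin{equation}\label{eq:yh}
v(h)y_h\equiv u(h)\pmod q\qquad\text{and}\qquad|y_h|\leq q/A.
\end{equation}
Define
\[
j:=\bigg\lceil\frac{2D\log q}{\log A}\bigg\rceil,\qquad\text{so that}\qquad2D\leq j\leq\frac{3D\log q}{\log A}.
\]
By this choice and \eqref{eq:H0} we have
\begin{equation}\label{eq:params}
A^j\geq q^{2D}\qquad\text{and}\qquad H^{4j^2}\leq q^{1/2}.
\end{equation}
Since $H\geq2$, it follows that $j\leq\sqrt{\log q}$ and $(2j)!\leq(2j)^{2j}\leq H^{2j^2}$. Also $H_0\geq2$ implies that $\log q>49$.

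\begin{lemma}\label{lem:lift}
If $|\mathcal S|\geq2j$, then there are $U(x),V(x)\in\mathbb Z[x]$ of degree less than $j$, with coefficients at most $q^j$ in absolute value, such that $V\neq0$ and
\[
V(h)y_h=U(h)\qquad\text{for all }h\in\mathcal S.
\]
\end{lemma}

\begin{proof}
Consider the integer matrix with $2j$ columns whose rows are
\[
(1,h,\dots,h^{j-1},\ y_h,hy_h,\dots,h^{j-1}y_h)\qquad(h\in\mathcal S).
\]
Since $q/A\geq1$, every minor of this matrix has absolute value at most
\begin{equation}\label{eq:minor}
(2j)!\,H^{j^2}(q/A)^j\leq q^{1/2}\cdot q^{j-2D}<q^{j-D},
\end{equation}
by \eqref{eq:params}.

Let $X$ be a $2j\times2j$ submatrix. For $0\leq i<j-D$ the polynomials $-x^iu(x)$ and $x^iv(x)$ have degree less than $j$. Let $\mathbf c_i\in\mathbb Z^{2j}$ list the coefficients of the first and then of the second. By \eqref{eq:yh} we have $X\mathbf c_i\equiv0\pmod q$.

Suppose that $p^e\|q$. Since $\mathcal S$ is non-empty we have $v\not\equiv0\pmod p$, and so the $\mathbf c_i$ are linearly independent mod $p$. They are therefore among the columns of an integer matrix $C$ with $p\nmid\det C$. Now $j-D$ columns of $XC$ are divisible by $p^e$, so $p^{e(j-D)}$ divides $\det X$. This holds for each $p\mid q$, so $q^{j-D}$ divides $\det X$. Hence $\det X=0$ by \eqref{eq:minor}.

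The full matrix thus has rank less than $2j$. By Cramer's rule its kernel contains a non-zero vector whose entries are zero or minors up to sign. This vector lists the coefficients of $-U$ and $V$. If $V=0$ then $U$ has at least $2j$ roots, so $U=0$ too, which is impossible.
\end{proof}

\subsection{The lifted function has a pole}

\begin{lemma}\label{lem:pole}
If $|\mathcal S|\geq3j$, then $U/V$ is not a polynomial.
\end{lemma}

\begin{proof}
Suppose that $\rho:=U/V\in\mathbb Q[x]$, so that $\deg\rho<j$. Let $t=j+D\leq2j$. We can choose distinct $h_1,\dots,h_t\in\mathcal S$ that are not roots of $V$, and then $\rho(h_i)=y_{h_i}$ for each $i$. Let $m=\prod_{i<i'}|h_i-h_{i'}|$, so that $m^2\leq H^{t^2}\leq\sqrt q$ by \eqref{eq:params}.

The Vandermonde determinant of the $h_i$ is $\pm m$. So if $P\in\mathbb Q[x]$ has degree less than $t$ and each $P(h_i)$ is a multiple of an integer $d$, then $mP\in d\,\mathbb Z[x]$. Taking $P=\rho$ and $d=1$ shows that $m\rho\in\mathbb Z[x]$. Next take $P=m(v\rho-u)$ and $d=q$, as we may by \eqref{eq:yh}. This gives
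\[
m^2u\equiv v\cdot m^2\rho\pmod q.
\]
Since $\deg\rho<j\leq\sqrt{\log q}$, this is a congruence of the form \eqref{eq:nonpoly}, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:box}]
We first note that $j\ll\Delta H$ in each case. In case (i) we may assume that $H>\log q$, as otherwise $\Delta\geq1$ and the proposition is trivial; then $j\leq H^{1/2}$. In case (ii) we have $j\leq(\log H)^{1/\epsilon}$, and in case (iii) we have $j\leq3D/\epsilon$. We may therefore assume that $|\mathcal S|\geq3j$, and take $U$ and $V$ from Lemma \ref{lem:lift}.

Write $U=WU_1$ and $V=WV_1$, where $W,U_1,V_1\in\mathbb Z[x]$ and $U_1,V_1$ are coprime in $\mathbb Q[x]$. By Lemma \ref{lem:pole} we have $U_1\neq0$ and $\deg V_1\geq1$. Mignotte's inequality \cite{Mi} states that if $P$ divides $Q\neq0$ in $\mathbb Z[x]$, then the coefficients of $P$ are at most $2^{\deg P}\|Q\|_2$ in absolute value. So those of $U_1$ and $V_1$ are at most $2^j\sqrt j\,q^j\leq q^{2j}$. If $R$ is the absolute value of their resultant, then
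\[
1\leq R\leq(2j)!\,q^{4j^2}\leq q^{5j^2}.
\]

Suppose that $h\in\mathcal S$ is not one of the fewer than $j$ roots of $W$. Then $U_1(h)=y_hV_1(h)$. As $R$ lies in the ideal of $\mathbb Z[x]$ generated by $U_1$ and $V_1$, we deduce that $V_1(h)$ divides $R$. Letting $F$ be the primitive part of $V_1$, we obtain
\[
|\mathcal S|\leq j+\#\{1\leq h\leq H:\ F(h)\mid R\}.
\]
Since $j\leq\sqrt{\log q}$, Proposition \ref{prop:divisors} applies with $\Lambda=(\log q)^3$. Its first part gives (i), and its second part, with $\epsilon/3$ in place of $\epsilon$, gives (ii). In case (iii) we have $R\leq q^{45D^2/\epsilon^2}$, so $\tau(R)\ll q^\epsilon$ by the divisor bound, and the third part completes the proof.
\end{proof}

\section{Putting it all together}

We use the following standard form of the large sieve, in which the points need not be well spaced.

\begin{lemma}\label{lem:LS}
Let $(\theta_n)$ be a finite sequence of reals and let $J$ be an interval of length $A$. Suppose that for each $m$ there are at most $Z$ indices $n$ with $\|\theta_n-\theta_m\|\leq1/A$. Then
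\[
\frac1A\sum_{a\in J}\bigg|\sum_n\beta_ne(a\theta_n)\bigg|^2\ll Z\sum_n|\beta_n|^2.
\]
\end{lemma}

\begin{proof}
After multiplying each $\beta_n$ by a complex number of modulus one, we may assume that $J=[0,A)$. The Fej\'er kernel satisfies
\[
\mathcal K(t):=\sum_{|a|<2A}\bigg(1-\frac{|a|}{2A}\bigg)e(at),\qquad0\leq\mathcal K(t)\ll\frac A{(1+A\|t\|)^2},
\]
and its coefficients are at least $1/2$ on $J$. So the sum over $a\in J$ is at most
\[
2\sum_{m,n}|\beta_m\beta_n|\,\mathcal K(\theta_m-\theta_n)\leq2\sum_m|\beta_m|^2\sum_n\mathcal K(\theta_m-\theta_n).
\]
Each arc of length $1/A$ in $\mathbb R/\mathbb Z$ contains at most $Z$ of the $\theta_n$, so the inner sum is $O(AZ)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sieve}]
Take $\theta_n=g(n)/q$. If $\|\theta_n-\theta_m\|\leq1/A$, then $g(n)\equiv g(m)+y\pmod q$ for some integer $y$ with $|y|\leq q/A$. Cover $I$ by $O(N/H)$ intervals $(M,M+H]$ with $M\in\mathbb Z$, and apply Proposition \ref{prop:box} to each of them with $b\equiv g(m)\pmod q$. This shows that we may take $Z\ll\Delta N$ in Lemma \ref{lem:LS}.
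\end{proof}

We record the case needed below. Let $g$ be as in Theorem \ref{thm:sieve}, suppose that $N\geq q^\delta$ and $q^\delta\leq A\leq q$, and put $\eta_0=\delta^2/(288D^2)$. Then $H\geq q^{4\eta_0}$. Part (iii) with $\epsilon=\eta_0$ shows that if $|\beta_n|\leq1$ then
\begin{equation}\label{eq:power}
\frac1A\sum_{a\in J}\bigg|\sum_{n\in I}\beta_n\,e\bigg(\frac{ag(n)}q\bigg)\bigg|^2\ll_{D,\delta}N^2q^{-3\eta_0}.
\end{equation}
(If $H<2$ then $q$ is bounded and this is trivial.) By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:L1}
\sum_{a\in J}\bigg|\sum_{n\in I}\beta_n\,e\bigg(\frac{ag(n)}q\bigg)\bigg|\ll_{D,\delta}AN/q^{\delta^2/(200D^2)}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $q$ is large, so that $g$ is non-polynomial mod $q$ by Lemma \ref{lem:criteria}(b). Apply \eqref{eq:power} with $D=\deg g$ and $\beta_n=\chi(f(n))$, so that $\eta_0=\eta$. Each exceptional $a$ contributes at least $N^2q^{-2\eta}/A$ to the left side, so there are $O(A/q^\eta)$ of them.
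\end{proof}

\section{Differencing in two variables}

To prove Theorem \ref{thm:fractions} we use van der Corput's inequality to remove all but one of the linear forms $L_i$. Moving parallel to the remaining form then provides the average over $a$. We write $\mathbb E$ for an average over a square $\mathcal Q\subset\mathbb Z^2$ containing $B\times B$ lattice points.

\begin{lemma}\label{lem:vdC}
Let $w\in\mathbb Z^2$, and let $\Theta,\Psi:\mathbb Z^2\to\mathbb C$ be bounded by $1$, with $\Theta(z+w)=\Theta(z)$ for all $z$. For any integer $K$ with $2\leq K\leq B$,
\[
|\mathbb E\,\Theta(z)\Psi(z)|^2\ll_w\max_{1\leq h<K}\big|\mathbb E\,\Psi(z+hw)\overline{\Psi(z)}\big|+\frac1K+\frac KB.
\]
\end{lemma}

\begin{proof}
Translating $z$ by $hw$, with $|h|\leq K$, changes the average of a bounded function by $O_w(K/B)$. Hence
\[
|\mathbb E\,\Theta(z)\Psi(z)|\leq\mathbb E\bigg|\frac1K\sum_{h=1}^K\Psi(z+hw)\bigg|+O_w(K/B).
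\]
Now apply the Cauchy--Schwarz inequality and expand the square. The diagonal terms contribute at most $1/K$, and in each of the other terms we translate $z$ once more.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fractions}]
We may assume that $q$ is large. For each $i$ choose a linear form $L_i'$ such that $L_i,L_i'$ is a basis of the integral linear forms. Let $w_i\in\mathbb Z^2$ satisfy $L_i(w_i)=0$ and $L_i'(w_i)=1$. Factoring $f$, and expanding $g$ in partial fractions, gives
\[
f(m/n)=\kappa\prod_{i=0}^kL_i^{e_i}\qquad\text{and}\qquad g(m/n)=\sum_{i=0}^kG_i(L_i'/L_i),
\]
with $\kappa\in\mathbb Q^*$, $e_i\in\mathbb Z$ and $G_i\in\mathbb Q[t]$. Since $g$ is non-constant, we can label the forms so that $G_0$ has degree $d\geq1$. Let $\gamma$ be its leading coefficient. Let $\mathcal M$ be the product of the absolute values of the numerator and denominator of $\kappa$, and of the denominators of all coefficients of the $G_i$.

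Let $\mathcal P_i(s)$ be the class of functions $\phi(L_i)e(P(L_i,L_i'))$ on $\mathbb Z^2$, where $|\phi|\leq1$ and, for each value of $L_i$, the function $P$ is a real polynomial of degree at most $s$ in $L_i'$. Extend the summand by zero to the pairs omitted from $\sum^*$. It is then a product $\Phi=\Phi_0\cdots\Phi_k$ with $\Phi_i\in\mathcal P_i(d_i)$, where $d_i=\max\{\deg G_i,0\}$, and $\Phi_i$ vanishes unless $(L_i,q)=1$.

We use the coordinates $x=L_0$ and $a=L_0'$, and put $B=\lceil q^{\delta/2}\rceil$. Translating the range $J\times I$ by a vector of size $O(B)$ changes the sum by $O(|I||J|q^{-\delta/2})$. Averaging over such translations, it suffices to prove that $\mathbb E\,\Phi\ll q^{-\eta}$ on every $B\times B$ square in the $(x,a)$-plane. Let $K=\lceil q^\theta\rceil$, where $0<\theta\leq\delta/4$ is fixed below.

The operation $\Psi(z)\mapsto\Psi(z+hw)\overline{\Psi(z)}$ preserves each class $\mathcal P_i(s)$. When $w=w_i$ and $s\geq1$, it maps $\mathcal P_i(s)$ into $\mathcal P_i(s-1)$. Moreover the functions in $\mathcal P_i(0)$ are invariant under translation by $w_i$. For each $i=1,\dots,k$ in turn we apply Lemma \ref{lem:vdC} with $w=w_i$, first $d_i$ times with $\Theta=1$, and then once with $\Theta$ equal to the $i$th factor, which removes that factor. This takes $s:=\sum_{i=1}^k(d_i+1)$ steps. Finally we apply the lemma $d-1$ times with $w=w_0$ and $\Theta=1$.

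Only the factor coming from $\Phi_0$ remains, and we follow the leading coefficient of its phase as a polynomial in $a$. Initially this is $c\lambda(x)/q$ with $\lambda(x)=\gamma x^{-d}$, interpreted mod $q$. A step along $hw_i$ with $i\neq0$ replaces $\lambda(x)$ by
\[
\partial_t\lambda(x):=\lambda(x+t)-\lambda(x),\qquad\text{where }t=hL_0(w_i)\neq0.
\]
A step along $hw_0$ multiplies $\lambda$ by $h$ times the current degree, and lowers that degree by one. We conclude that
\begin{equation}\label{eq:final}
|\mathbb E\,\Phi|^{2^{s+d-1}}\ll\bigg|\mathbb E\,\phi(x)\,e\bigg(\frac{ca\lambda(x)}q\bigg)\bigg|+q^{-\theta},
\end{equation}
where $|\phi|\leq1$ and
\[
\lambda(x)=\gamma\,d!\,h_1\cdots h_{d-1}\,\partial_{t_1}\cdots\partial_{t_s}x^{-d},
\]
for some non-zero integers $h_i$ and $t_i$ of size $O(K)$.

Let $\gamma'$ be the denominator of $\gamma$. We can write $\gamma'\lambda=u/v$ with $u\in\mathbb Z[x]$ and
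\[
v(x)=\prod_{E\subset\{1,\dots,s\}}\Big(x+\sum_{i\in E}t_i\Big)^d,
\]
and $\phi(x)$ vanishes unless $(v(x),q)=1$. If a non-zero rational function vanishes at infinity, then so does its image under $\partial_t$, and this image is non-zero when $t\neq0$. Therefore $u\neq0$ and $\deg u<\deg v=2^sd$.

The coefficients of $u$ are $O(K^C)$ for some $C=C(f,g)$. We fix $\theta$ so that $C\theta<1/2$. Then $u/v$ is non-polynomial mod $q$ by Lemma \ref{lem:criteria}(c), and hence so is $c\overline{\gamma'}u/v$. By \eqref{eq:L1}, with $D=2^sd$ and with $\delta/2$ in place of $\delta$, the first term on the right of \eqref{eq:final} is $\ll q^{-\delta^2/(800D^2)}$. The theorem follows.
\end{proof}

\section{Corollaries}

\begin{proof}[Proof of Corollary \ref{cor:sqrt}]
The case $N=1$ is trivial. Otherwise $2\leq N\leq H_0$, so that $H=N$. By Theorem \ref{thm:sieve}(iii), the mean square of the sum over $a\in J$ is $O(q^\epsilon N)$. So the sum exceeds $N^{1/2}q^\epsilon$ in absolute value for only $O(A/q^\epsilon)$ values of $a$.
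\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bilinear}]
The function $c/x$ is non-polynomial mod $q$ by Lemma \ref{lem:criteria}(a). Apply \eqref{eq:L1} with $D=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:square}]
We may assume that $r$ is large. The map $t\mapsto\chi(1+tr)$ is an additive character mod $r$, so it equals $e(Ct/r)$ for some integer $C$. If a prime $p$ divided both $C$ and $r$, then $\chi$ would be induced from a character mod $r^2/p$. Hence $(C,r)=1$.

Put $u=f_+'f_--f_+f_-'$ and $v=f_+f_-$. If $(v(n),r)>1$ then $\chi(f(n+ar))=0$ for every $a$. Otherwise
\[
f_\pm(n+ar)\equiv f_\pm(n)\big(1+arf_\pm'(n)\overline{f_\pm(n)}\big)\pmod{r^2},
\]
and so
\[
\chi(f(n+ar))=\chi(f(n))\,e\bigg(\frac{aCu(n)\overline{v(n)}}r\bigg).
\]
Now $u/v=f'/f$ has a pole because $f$ is non-constant, so $Cu/v$ is non-polynomial mod $r$ by Lemma \ref{lem:criteria}(b). The result follows from \eqref{eq:L1} with modulus $r$ and $D=2\deg f$.
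\end{proof}

\end{document}
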